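\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Fundamental groups of rigid spaces with projective reduction, and their nilpotent quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{thm}{\bf\thethm}\ }
\newcommand{\pf}{\par\noindent{\sc Proof:}\ }
\newcommand{\epf}{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}
\maketitle
\footnotetext[0]{2020 \textit{Mathematics Subject Classification}. 14G22, 14F35}
\footnotetext[0]{\textit{Key words and phrases}. Projective reduction, unipotent fundamental group, independence of $\ell$, abeloid variety}

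\begin{abstract}
Let $X$ be a smooth proper rigid space over a $p$-adic field having a formal model with projective special fibre. We construct a smooth projective variety $Y$ and a homomorphism from the geometric \'etale fundamental group of $X$ to that of $Y$. It induces an isomorphism of $\Q_\ell$-unipotent completions for every prime $\ell$, including $\ell=p$, and of maximal pro-$\ell$ quotients for almost all $\ell$. So the unipotent fundamental groups of these spaces are exactly those of complex projective manifolds. In particular they are defined over $\Q$, independent of $\ell$ and quadratically presented. We deduce a topological criterion for the Picard variety of $X$ to be algebraic.
\end{abstract}

\begin{center}{\bf Introduction}\end{center}

Let $K$ be a complete discretely valued extension of $\Q_p$ with perfect residue field $k$, and let $C$ be the completion of an algebraic closure of $K$. Let $X$ be a smooth, proper, geometrically connected rigid space over $K$. One says that $X$ has {\it projective reduction} if the special fibre of some formal model of $X$ is a projective $k$-scheme. No condition is put on its singularities, and no ample line bundle is required to lift, so $X$ need not be algebraic. Following work of Li \cite{li}, this was proposed by Hansen and Li \cite{hali} and by Scholze \cite{icm} as the $p$-adic counterpart of the K\"ahler condition. The analogy is not perfect: Hodge symmetry holds in degree one \cite{hali}, but Petrov showed that it fails in general \cite{pe}.

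Here we test the analogy on the fundamental group. For a compact K\"ahler manifold its nilpotent quotients are governed by two theorems. The unipotent completion is quadratically presented (Deligne, Griffiths, Morgan and Sullivan \cite{dgms}), and it is that of a smooth model of the Albanese image (Campana \cite{ca}), hence, by a theorem of Ueno \cite{ue}, that of a projective manifold. For a rigid space there is a further problem, which has no complex counterpart. One has only the profinite group $\pi_1(X)=\pi_1^{et}(X_C)$, and with it one unipotent completion $\pi_1(X)_{\Q_\ell}$ for each prime $\ell$. As $X$ cannot be transported to $\mathbb C$, nothing relates these groups to each other {\it a priori}. We show that they all come from a single algebraic variety. Write $\Pi^{(\ell)}$ for the maximal pro-$\ell$ quotient of a profinite group $\Pi$.

\begin{thm}\label{intro1} (Theorem \ref{main}) Suppose $X$ has projective reduction. There are a smooth projective variety $Y$ over a finite extension of $K$, with $\dim Y\le\dim X$, and a continuous homomorphism $u:\pi_1(X)\to\pi_1(Y)$ with the following properties.\\
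(a) For every prime $\ell$, including $\ell=p$, it induces an isomorphism $\pi_1(X)_{\Q_\ell}\cong\pi_1(Y)_{\Q_\ell}$.\\
(b) For all but finitely many $\ell$ it induces an isomorphism $\pi_1(X)^{(\ell)}\cong\pi_1(Y)^{(\ell)}$.
\end{thm}

Every complex projective manifold is homeomorphic to one defined over a number field, and the latter gives rise to rigid spaces with projective reduction. So the unipotent fundamental groups which occur are precisely those of complex projective manifolds.

The closest earlier result in rigid geometry is due to Petrov and Zavyalov \cite{pz}. For $K$ finite over $\Q_p$ they prove that the algebra $R\Gamma(X_C,\Q_\ell)$ is formal {\it provided that} $X$ satisfies the weight-monodromy conjecture, and they ask whether projective reduction suffices (\cite{pz} Question 1.5). They also show that Kodaira surfaces have non-zero Massey products of classes of degree one, so the hypothesis of Theorem \ref{intro1} cannot be dropped. Finiteness theorems for tame fundamental groups of general rigid spaces are proven in \cite{ahls}. Our argument uses no weights, and so applies to any perfect residue field. It answers the part of the question of Petrov and Zavyalov which concerns the fundamental group. We do {\it not} prove formality in higher degrees, and we do not claim that $u$ itself is an isomorphism.

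\begin{thm}\label{intro2} (Corollaries \ref{quad}, \ref{alg}) Suppose $X$ has projective reduction.\\
(a) There is a Lie algebra $\mathfrak g$ over $\Q$ with finitely many generators and quadratic relations such that, for every $\ell$, the Lie algebra of $\pi_1(X)_{\Q_\ell}$ is the completion of $\mathfrak g\otimes\Q_\ell$.\\
(b) If for one $\ell$ this Lie algebra has no non-zero abelian direct factor, then $\Pic^0_X$ is an abelian variety.
\end{thm}

The plan of passing to the Albanese image and applying a criterion of Stallings \cite{st} is Campana's. We indicate in two special cases what is needed to carry it out; in general the two have to be combined.\\
Case 1: $X$ is a closed subspace of an abeloid variety $A$. If only finitely many translations preserve $X$, then the higher Gauss maps of $X$ provide $\dim X$ independent meromorphic functions, and $X$ is bimeromorphic to a projective variety. Otherwise $X$ is a bundle of abeloid varieties over a space of this kind. The bundle need not be trivial, but the direction of its fibres can be split off in the Tate module of $A$. This is why $u$ is only a homomorphism of groups and is not constructed from a morphism $X\to Y$.\\
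Case 2: There is a fibration $h:X\to W$ over a curve of positive genus which is bijective on $H^1$. By the criterion of Stallings it suffices to know that the class of a fibre $F$ is non-zero in $H^2(X_C,\Q_\ell)$. On a K\"ahler manifold one integrates a power of the K\"ahler form over $F$. Our substitute is a class $c(L)$ attached to a very ample line bundle $L$ on the special fibre. The transition functions of $L$ lift to a cocycle only up to functions congruent to $1$. For $\ell\neq p$ these have canonical $\ell$-th roots and do no harm. For $\ell=p$ they have none, but their systems of $p$-power roots have logarithms in the period sheaf $\mathbb B^+_{dR}$, and we get
$$c(L)\in H^2(X_C,\Z_p)\otimes B^+_{dR}.$$
We show that on $F$ the top power of $c(L)$ is a non-zero multiple of the class of a finite set of points, although $F$ may carry no divisors at all.

Section \ref{secclass} contains the construction of $c(L)$. In section \ref{secabel} we prove the rigid version of Ueno's theorem. In section \ref{secmain} we construct $Y$ and $u$ and reduce Theorem \ref{intro1} to an injectivity statement in cohomology, which is proven in section \ref{secproof}. The applications are in section \ref{secappl}.

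\medskip
{\it Notations:} We let $\cO_K$ be the valuation ring of $K$ and $\varpi$ a uniformizer. Rigid spaces are viewed as adic spaces, and formal models are flat and topologically of finite type over $\cO_K$. We replace $K$ by a finite extension whenever convenient; this preserves projective reduction. A {\it manifold} is a smooth, proper, geometrically connected rigid space over $K$. Cohomology groups $H^*(X,.)$ and fundamental groups $\pi_1(X)$ are the \'etale ones of $X_C$, and base points are omitted. We fix a compatible system of primitive roots of unity in $C$ and thereby drop all Tate twists. The letter $\Lambda$ stands for $\Q_\ell$ or $\F_\ell$. For a profinite group $\Pi$ cohomology is continuous cohomology, and $\Pi_{\Q_\ell}$ is the Tannaka group of the category of continuous unipotent representations on finite dimensional $\Q_\ell$-vector spaces. We use without comment the proper mapping theorem, Stein factorization and GAGA.

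\section{Chern classes of line bundles on the special fibre}
\label{secclass}

\para\label{facts} Let $X$ be smooth and proper of pure dimension $n$. The following facts hold for every prime $\ell$. See \cite{hu} for $\ell\ne p$, and \cite{sch}, \cite{lrz} in general.\\
(i) The groups $H^i(X,\Z/\ell^\nu)$ are finite.\\
(ii) A smooth closed subspace $i:X_1\to X$ of pure codimension $c$ has a class in $H^{2c}_{X_1}(X,\Z/\ell^\nu)$. Where $X_1$ is defined by $c$ functions with independent differentials, it is the product of their Kummer classes. Multiplication by it defines Gysin maps $i_*$, which are transitive and satisfy the projection formula. We write $[X_1]=i_*1$. If $g:X'\to X$ is smooth along $g^{-1}(X_1)$, then $g^*[X_1]=[g^{-1}(X_1)]$.\\
(iii) There is a trace $\int_X:H^{2n}(X,\Z_\ell)\to\Z_\ell$ which takes the class of every $C$-point to $1$. If $X$ is a manifold it is bijective, and $H^*(X,\Lambda)$ satisfies Poincar\'e duality.

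In an algebra with Poincar\'e duality every non-zero homogeneous ideal contains the top degree. So {\it a homomorphism of graded algebras whose source satisfies Poincar\'e duality is injective as soon as it is non-zero in the top degree}.

\para A {\it modification} is a surjective morphism of reduced irreducible proper rigid spaces which is an isomorphism over a dense Zariski open subset. All our blowing ups have nowhere dense centres. Every reduced proper rigid space can be made smooth by a finite sequence of blowing ups \cite{te}.

\begin{lem}\label{blow} (a) If $X$ has projective reduction, so has every blowing up of $X$.\\
(b) A modification $X'\to X$ of manifolds induces an isomorphism $\pi_1(X')\cong\pi_1(X)$ and an injection $H^*(X,\Lambda)\to H^*(X',\Lambda)$.
\end{lem}

\pf (a) Extend the ideal of the centre to a coherent ideal on a formal model $\mathfrak X$ with projective special fibre. The formal Proj of its Rees algebra is a formal model of the blowing up, and its special fibre is projective over $\mathfrak X_k$.

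(b) We work over $C$. Let $n=\dim X$. The points of $X'$ which are not isolated in their fibre form a closed analytic subset of dimension at most $n-1$, whose image in $X$ has dimension at most $n-2$. Over the complement $U$ of this image our map is finite, hence an isomorphism because $X$ is normal. Let $X'_1\to X'$ be a connected finite \'etale covering, and let $X'_1\to X_1\to X$ be the Stein factorization. Then $X_1$ is normal of pure dimension $n$, finite over $X$ and \'etale over $U$. By purity of the branch locus, applied to the regular rings of functions on the affinoid open subsets of $X$, it is \'etale over $X$. The morphism $X'_1\to X_1\times_XX'$ of finite \'etale coverings of $X'$ is an isomorphism over $U$, hence everywhere. Conversely, a connected finite \'etale covering of $X$ is irreducible, so it stays connected over $U$ and thus over $X'$. This proves the first claim. The class of a point of $U$ pulls back to the class of a point, so the second claim follows from \ref{facts}.\epf

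\para\label{periods} Let $X$ be smooth and proper and fix $\ell$. We use the pro-\'etale site of $X_C$ from \cite{sch}. Let $\cO$ be its (uncompleted) structure sheaf, and let $\cO^{\circ\circ}$ be the subsheaf of those $x$ which locally satisfy $|x|\le|\varpi|^\epsilon$ for some rational $\epsilon>0$. Put
$$\mathcal Q=\cO^\times/(1+\cO^{\circ\circ}),\qquad \mathcal G=\varprojlim_{x\mapsto x^\ell}\cO^\times,$$
and let $\mathcal U\subset\mathcal G$ be the preimage of $1+\cO^{\circ\circ}$ under the projection $\mathcal G\to\cO^\times$. We have a commutative diagram with exact rows, the upper one being the Kummer sequence:
\begin{gather}\begin{array}{ccccccccc}
0&\longrightarrow&\Z_\ell&\longrightarrow&\mathcal G&\longrightarrow&\cO^\times&\longrightarrow&0\\
&&\downarrow&&\|&&\downarrow&&\\
0&\longrightarrow&\mathcal U&\longrightarrow&\mathcal G&\longrightarrow&\mathcal Q&\longrightarrow&0.
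\end{array}\tag{$*$}\end{gather}
Here $\Z_\ell$ denotes the sheaf $\varprojlim\Z/\ell^\nu$. We now define a domain $B_\ell$, a non-zero element $t\in B_\ell$, a sheaf of $B_\ell$-algebras $\mathbb B_\ell$ and a homomorphism $\lambda:\mathcal U\to\mathbb B_\ell$ {\it whose restriction to $\Z_\ell$ is multiplication by $t$}.

If $\ell\ne p$, the binomial series shows that $1+\cO^{\circ\circ}$ is uniquely $\ell$-divisible, so that $\mathcal U=\Z_\ell\times(1+\cO^{\circ\circ})$. We take $B_\ell=\Z_\ell$, $\mathbb B_\ell=\Z_\ell$, $t=1$, and for $\lambda$ the first projection.

If $\ell=p$ we take $B_p=B^+_{dR}$ and $\mathbb B_p=\mathbb B^+_{dR}$. A section $x=(x_0,x_1,\ldots)$ of $\mathcal U$ over an affinoid perfectoid object with completed rings $(R,R^+)$ defines an element of the tilt $R^{\flat+}$. Let $\xi$ generate the kernel of $\theta:W(R^{\flat+})\to R^+$. Since $\theta([x]-1)=x_0-1$ is topologically nilpotent, a power of $[x]-1$ lies in $(p,\xi)$. So the series $\log[x]$ converges $p$-adically in $W(R^{\flat+})[1/p]/\xi^j$ for every $j$. We put $\lambda(x)=\log[x]$. Then $t=\lambda(1)$, for the generator $1$ of $\Z_p\subset\mathcal U$, is Fontaine's uniformizer of $B^+_{dR}$.

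In both cases the natural ring homomorphism
$$H^*(X,\Z_\ell)\otimes_{\Z_\ell}B_\ell\longrightarrow H^*(X_{C,proet},\mathbb B_\ell)$$
is bijective. For $\ell=p$ this is \cite{sch} Theorem 8.4.

\para\label{chern} Let $\mathfrak X$ be a formal model of $X$ and let $sp$ be the specialization map. A unit on $\mathfrak X_k$ lifts locally to a unit on $\mathfrak X$, uniquely up to $1+\varpi\cO_{\mathfrak X}$. This gives a homomorphism $sp^{-1}\cO^\times_{\mathfrak X_k}\to\mathcal Q$. So a line bundle $L$ on $\mathfrak X_k$ defines a $\mathcal Q$-torsor. Applying the boundary map of the lower row of $(*)$ and then $\lambda$ we obtain
$$c(L)\in H^2(X,\Z_\ell)\otimes B_\ell.$$
This class is compatible with pull back along morphisms of formal models. A section $\sigma$ of $L$ trivializes the torsor on the open subset $X_\sigma=sp^{-1}(\{\sigma\ne0\})$. It therefore determines a lift of $c(L)$ to relative cohomology,
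$$c(L,\sigma)\in H^2(X,X_\sigma;\mathbb B_\ell).$$
For $\ell=p$ the construction imitates that of the crystalline Chern class. The sheaf $\mathcal Q$ plays a prominent role in Heuer's work on line bundles, see \cite{he}.

\begin{pro}\label{degree} Let $F$ be smooth, proper, non-empty and of pure dimension $r$. Let $\mathfrak F$ be a formal model of $F$ and let $L$ be a very ample line bundle on $\mathfrak F_k$. After a finite extension of $K$ there is a non-empty finite reduced subspace $P\subset F$ such that for every $\ell$
$$c(L)^r=t^r[P]\quad\mbox{ in }H^{2r}(F,\Z_\ell)\otimes B_\ell.$$
\end{pro}

\pf If $r=0$ take $P=F$. Let $r\ge1$.\\
{\it Step 1:} The projective scheme $\mathfrak F_k$ has dimension $r$. Enlarging $K$ we find sections $\sigma_0,\ldots,\sigma_r$ of $L$ without common zero. They define a finite surjective morphism $\mathfrak F_k\to{\bf P}^r_k$. Let $\mathfrak V\subset\mathfrak F$ be the affine open formal subscheme where $\sigma_0\neq0$, with generic fibre $V$, and lift $\sigma_i/\sigma_0$ to $x_i\in\cO(\mathfrak V)$ for $1\le i\le r$. The algebra $\cO(\mathfrak V)$ is finite over $\cO_K\langle x_1,\ldots,x_r\rangle$, since this is so modulo $\varpi$. Hence $x=(x_1,\ldots,x_r)$ is a finite morphism from $V$ to the closed unit polydisk. As $V$ is non-empty, reduced and of pure dimension $r$, and $K$ has characteristic zero, this morphism is surjective, and it is \'etale outside the zero set of some non-zero function $\delta$ on the polydisk. Choose $a\in(\varpi\cO_K)^r$ with $\delta(a)\neq0$ and replace the lifts $x_i$ by the lifts $x_i-a_i$. Then $P=x^{-1}(0)$ is finite, reduced and non-empty, and the $x_i$ are coordinates at its points.\\
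{\it Step 2:} Let $F^\circ=F_{\sigma_1}\cup\ldots\cup F_{\sigma_r}$. Then $F=V\cup F^\circ$ is an open covering and $P\cap F^\circ=\emptyset$. By excision the vertical maps in
$$\begin{array}{ccc}
H^{2r}(F,F-P;\Z_\ell)&\longrightarrow&H^{2r}(F,F^\circ;\mathbb B_\ell)\\
\downarrow&&\downarrow\\
H^{2r}(V,V-P;\Z_\ell)&\longrightarrow&H^{2r}(V,V\cap F^\circ;\mathbb B_\ell)
\end{array}$$
are bijective. On $V$ the $\mathcal Q$-torsor of $L$ is trivialized by $\sigma_0$, and on $V\cap F_{\sigma_i}$ the trivialization $\sigma_i$ differs from this one by the image in $\mathcal Q$ of the unit $x_i$. Let $\kappa_i\in H^2(V,\{x_i\neq0\};\Z_\ell)$ be the Kummer class of $x_i$. By $(*)$ and the property of $\lambda$ stated in \ref{periods}, the restriction of $c(L,\sigma_i)$ to $V$ is $t$ times the image of $\kappa_i$. Consequently $c(L,\sigma_1)\cdots c(L,\sigma_r)$, in the upper right corner, is $t^r$ times the image of the element of the upper left corner which corresponds to $\kappa_1\cdots\kappa_r$. Forgetting supports, the first element becomes $c(L)^r$, and the second becomes $[P]$ by \ref{facts}(ii).\epf

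\section{Closed subspaces of abeloid varieties}
\label{secabel}

\para\label{abeloid} An {\it abeloid variety} $A$ is a manifold with a group structure; see \cite{bl}, \cite{lu} for the following. The group $A(C)$ is commutative and divisible, and the Tate module $T(A)=\varprojlim A[n](C)$ is free of rank $2\dim A$ over $\Zh$. There is a dual abeloid variety $A^\vee=\Pic^0_A$, with $A^{\vee\vee}=A$ and $T(A^\vee)=\Hom(T(A),\Zh)$, functorially in $A$. As $K$ has characteristic zero, closed subgroups of $A$ are smooth and their identity components are abeloid varieties.

Let $S\subset A$ be an abeloid subvariety. Then $T(S)$ is a direct summand of $T(A)$. Let $\overline A$ be the dual of the identity component of the kernel of $A^\vee\to S^\vee$. The natural homomorphism $q:A\to\overline A$ identifies $T(\overline A)$ with $T(A)/T(S)$. Comparing ranks we see that $q$ is surjective and that its kernel has identity component $S$. Since all maps $A[n](C)\to\overline A[n](C)$ are surjective, the kernel is divisible, hence equal to $S$. We write $\overline A=A/S$.

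The connected coverings $n:A\to A$ define a surjection $\pi_1(A)\to T(A)$. So every $\chi\in\Hom(T(A),\Z_\ell)$ defines a class $[\chi]\in H^1(A,\Z_\ell)$. These classes are compatible with homomorphisms. They are invariant under translations, because a translation lifts to each of the coverings.

\begin{lem}\label{volume} Let $S$ be an abeloid variety of dimension $s$ and let $\chi_1,\ldots,\chi_{2s}$ be a basis of $\Hom(T(S),\Z_\ell)$. Then $[\chi_1]\cdots[\chi_{2s}]$ is a unit multiple of the class of a point.
\end{lem}

\pf We may assume $s>0$. By \ref{facts}(iii) we must show that the product is non-zero modulo $\ell$. The map $H^*(S,\F_\ell)^{\otimes2s}\to H^*(S^{2s},\F_\ell)$ takes a tensor product of classes of points to the class of a point, so it is injective by \ref{facts}. The sum map $S^{2s}\to S$ pulls $[\chi_i]$ back to $\sum_j{\rm pr}_j^*[\chi_i]$. The component of multidegree $(1,\ldots,1)$ of the pull back of our product is therefore
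$$\sum_\tau{\rm sign}(\tau)\,[\chi_{\tau(1)}]\otimes\ldots\otimes[\chi_{\tau(2s)}],$$
the sum over all permutations $\tau$. It is non-zero since the $[\chi_i]$ are linearly independent modulo $\ell$.\epf

Over $\mathbb C$ the next statement is part of a theorem of Ueno \cite{ue}. The use of higher order Gauss maps in this context is taken from Abramovich \cite{ab}.

\begin{pro}\label{ueno} Let $Z$ be a reduced, geometrically irreducible closed subspace of an abeloid variety $A$. Suppose that only finitely many $a\in A(\overline K)$ satisfy $a+Z=Z$. After a finite extension of $K$ there are a sequence of blowing ups $\Gamma\to Z$ with $\Gamma$ a manifold, and a modification $\Gamma\to W$ with $W$ a smooth projective variety.
\end{pro}

\pf Let $m=\dim Z$ and $g=\dim A$. We may assume $m>0$.\\
{\it Step 1:} Let $Z_1\to Z$ be a resolution of singularities, and choose $z\in Z(K)$ near which it is an isomorphism. Choose a basis $\omega_1,\ldots,\omega_g$ of the invariant $1$-forms on $A$ such that $\omega_1,\ldots,\omega_m$ give a basis of the cotangent space of $Z$ at $z$. On $Z_1$ let $\partial_1,\ldots,\partial_m$ be the meromorphic vector fields dual to $\omega_1,\ldots,\omega_m$, and write
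$$\omega_j=\sum_{i\le m}a_{ji}\,\omega_i\qquad(m<j\le g).$$
Let $\mathcal F$ be the set of all iterated derivatives $\partial^\alpha a_{ji}$, including the $a_{ji}$ themselves. These are meromorphic functions on $Z_1$, regular at $z$. We claim that their differentials span the cotangent space at $z$.

The logarithm of $A$ provides coordinates $y_1,\ldots,y_g$ on a small polydisk around $z$ in $A$, vanishing at $z$, with $dy_j=\omega_j$. In these coordinates the translations by small elements of $A$ are the translations by small vectors. Near $z$ the space $Z$ is a graph
$$y_j=\varphi_j(y_1,\ldots,y_m)\qquad(m<j\le g),$$
and we have $\partial_i=\partial/\partial y_i$ and $a_{ji}=\partial_i\varphi_j$. If the claim fails, there is a non-zero $(v_1,\ldots,v_m)\in K^m$ such that $\partial_v=\sum v_i\partial_i$ satisfies $(\partial^\alpha\partial_v\varphi_j)(0)=0$ for all $j>m$ and all $\alpha\neq0$. Then $\partial_v\varphi_j$ is a constant $v_j$. So the graph is stable under translation by $\mu(v_1,\ldots,v_g)$ for all small $\mu\in K$. For the corresponding points $a_\mu\in A(K)$ the closed subset $Z\cap(a_\mu+Z)$ contains a non-empty open subset of $Z$. By irreducibility $a_\mu+Z=Z$ for infinitely many $a_\mu$, a contradiction.\\
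{\it Step 2:} Choose $m$ functions in $\mathcal F$ with independent differentials at $z$. Blowing up their loci of indeterminacy and resolving we get a manifold $Z_2$ and a morphism $Z_2\to({\bf P}^1)^m$ which is \'etale at some point. Let $Z_2\to N\to({\bf P}^1)^m$ be its Stein factorization. Then $N$ is finite over $({\bf P}^1)^m$, hence a projective variety, and it has dimension $m$. The map $Z_2\to N$ is an isomorphism over the dense Zariski open set where its fibres are finite, so it is a modification. Let $W\to N$ be a resolution of singularities by blowing ups. Blow up the inverse images of the successive centres, starting from $Z_2$, and resolve once more. The result is the desired $\Gamma$.\epf

\section{The comparison homomorphism}
\label{secmain}

From now on $X$ is a manifold with projective reduction.

\begin{pro}\label{alb} (Li, Hansen--Li) $\Pic^0_X$ is an abeloid variety, and the torsion subgroup of $\Pic(X_C)/\Pic^0_X(C)$ is finite. Let $A$ be the dual of $\Pic^0_X$ and let $f:X\to A$ be the Albanese map attached to a point of $X(K)$. Then
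$$f_*:\pi_1(X)^{ab}\longrightarrow T(A)$$
is surjective with finite kernel.
\end{pro}

\pf Li \cite{li} proves that the part of the Picard variety with a given Hilbert polynomial is proper. In \cite{hali}, section 2, it is shown that a line bundle which is torsion modulo $\Pic^0_X$ has the Hilbert polynomial of $\cO_X$. This gives the first assertion. (The representability of the Picard functor, on which these papers build, is due to Hartl and L\"utkebohmert \cite{halu} in the strictly semistable case and to Warner \cite{wa} in general.) The map $f$ is defined by the Poincar\'e bundle, see \cite{hali}, and $f^*$ identifies $\Pic^0_A$ with $\Pic^0_X$. By Kummer theory the map $\Hom(T(A),\Z/n)\to H^1(X,\Z/n)$ is thus the inclusion $\Pic^0_X(C)[n]\subset\Pic(X_C)[n]$, whose index is bounded independently of $n$.\epf

\para\label{geom} Let $Z=f(X)$, with its reduced structure. The stabilizer of $Z$ in $A$ is the intersection of the closed subsets $Z-z$ for $z\in Z(\overline K)$. Finitely many of them suffice, so it is a closed subgroup. Let $S$ be its identity component, let $s=\dim S$, let $q:A\to\overline A=A/S$ be the projection and let $\overline Z=q(Z)$. Then $Z=q^{-1}(\overline Z)$, and $\overline Z$ has finite stabilizer. Let $\overline Z\leftarrow\Gamma\to W$ be as in \ref{ueno}. Blowing up, starting from $X$, the inverse images of the successive centres of $\Gamma\to\overline Z$, and resolving, we obtain a manifold $X'$ and a commutative diagram of surjective morphisms
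$$\begin{array}{ccccc}
X'&\longrightarrow&\Gamma&\longrightarrow&W\\
\downarrow&&\downarrow&&\\
X&\stackrel{q\circ f}{\longrightarrow}&\overline Z.&&
\end{array}$$
Let $h:X'\to W$ be the upper row and let $f':X'\to A$ be induced by $f$. By \ref{blow}, $X'$ has projective reduction, $\pi_1(X')=\pi_1(X)$ and $\pi_1(\Gamma)=\pi_1(W)$.

\para\label{defu} Choose an elliptic curve $E$ over $K$ and put
$$Y=W\times E^s.$$
Then $\dim Y=\dim Z\le\dim X$ and $\pi_1(Y)=\pi_1(W)\times\Zh^{2s}$. Choose a homomorphism $\rho:T(A)\to\Zh^{2s}$ whose restriction to $T(S)$ is bijective. We define
$$u=(h_*,\,\rho\circ f'_*):\pi_1(X)=\pi_1(X')\longrightarrow\pi_1(W)\times\Zh^{2s}=\pi_1(Y).$$
The algebra $H^*(E^s,\Lambda)=H^*(\Zh^{2s},\Lambda)$ is an exterior algebra on $2s$ generators. Pull back along $h$ and along $\rho\circ f'_*$ gives a homomorphism of graded algebras
$$\psi:H^*(Y,\Lambda)=H^*(W,\Lambda)\otimes H^*(\Zh^{2s},\Lambda)\longrightarrow H^*(X',\Lambda).$$
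Likewise $H^*(\pi_1(Y),\Lambda)=H^*(\pi_1(W),\Lambda)\otimes H^*(\Zh^{2s},\Lambda)$. Checking on the two factors we see that the following square commutes:
\begin{gather}\begin{array}{ccc}
H^*(\pi_1(Y),\Lambda)&\stackrel{u^*}{\longrightarrow}&H^*(\pi_1(X'),\Lambda)\\
\downarrow&&\downarrow\\
H^*(Y,\Lambda)&\stackrel{\psi}{\longrightarrow}&H^*(X',\Lambda).
\end{array}\tag{$**$}\end{gather}

\begin{thm}\label{inj} The map $\psi$ is injective for $\Lambda=\Q_\ell$ and every $\ell$, and for $\Lambda=\F_\ell$ and all but finitely many $\ell$.
\end{thm}

We postpone the proof to section \ref{secproof}.

\begin{thm}\label{main} The homomorphism $u$ induces an isomorphism $\pi_1(X)_{\Q_\ell}\cong\pi_1(Y)_{\Q_\ell}$ for every $\ell$, and an isomorphism $\pi_1(X)^{(\ell)}\cong\pi_1(Y)^{(\ell)}$ for all but finitely many $\ell$. Moreover, for every $\ell$ the subalgebras of $H^*(X,\Q_\ell)$ and of $H^*(Y,\Q_\ell)$ generated by $H^1$ are isomorphic.
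\end{thm}

\pf Let $\Lambda=\Q_\ell$, or let $\Lambda=\F_\ell$ where $\psi$ is injective and $\ell$ does not divide the order of the kernel of $f_*$. By \ref{alb} and \ref{abeloid},
$$H^1(X',\Lambda)=\Hom(T(A),\Lambda)=\Hom(T(\overline A),\Lambda)\oplus\rho^*\Hom(\Zh^{2s},\Lambda).$$
The second summand lies in the image of $\psi$ by definition. So does the first, because $X'\to\overline A$ factors through $\Gamma$ and $H^1(\Gamma,\Lambda)=H^1(W,\Lambda)$. Thus $\psi$ is bijective in degree one.

The vertical maps in $(**)$ are bijective in degree one. The left one is injective in degree two. Indeed, for coefficients $\Z/\ell^\nu$ this follows from the Hochschild--Serre spectral sequence, and $H^2(\pi_1(Y),\Z_\ell)$ is the limit of the groups $H^2(\pi_1(Y),\Z/\ell^\nu)$ since the corresponding groups $H^1$ are finite. Hence $u^*$ is bijective on $H^1$ and injective on $H^2$, and Lemma \ref{stallings} below gives the first two assertions. Finally, $H^*(X,\Q_\ell)$ and $H^*(Y,\Q_\ell)$ both embed into $H^*(X',\Q_\ell)$, by \ref{blow} and \ref{inj}, and both embeddings are bijective in degree one.\epf

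\begin{lem}\label{stallings} (cf. Stallings \cite{st}) Let $u:\Pi\to\Pi'$ be a homomorphism of profinite groups such that $u^*$ is bijective on $H^1(.,\Lambda)$ and injective on $H^2(.,\Lambda)$. Then $u$ induces an isomorphism $\Pi_{\Q_\ell}\cong\Pi'_{\Q_\ell}$ if $\Lambda=\Q_\ell$, and an isomorphism $\Pi^{(\ell)}\cong\Pi'^{(\ell)}$ if $\Lambda=\F_\ell$.
\end{lem}

\pf Let $M$ be a unipotent representation of $\Pi'$ over $\Lambda$. By induction on $\dim M$ and the five lemma, $H^i(\Pi',M)\to H^i(\Pi,M)$ is bijective for $i\le1$ and injective for $i=2$. Taking $M=\Hom(M_1,M_2)$ we see that restriction along $u$ is fully faithful on unipotent representations and bijective on their extension groups. So it is an equivalence between the categories of unipotent representations, compatible with tensor products and with the forgetful functors. The groups in question are the Tannaka groups of these categories.\epf

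\section{The proof of Theorem \ref{inj}}
\label{secproof}

\para\label{fibres} We keep the notations of \ref{geom} and \ref{defu}, and put $n=\dim X$, $m=\dim W$ and $r=n-m-s$. Recall generic smoothness in characteristic zero (see \cite{bh}): a morphism from a smooth proper space to a manifold is smooth over a dense Zariski open subset of the target.

Choose a point $w\in W(K)$ over which $h$ is smooth and $\Gamma\to W$ is an isomorphism, and such that $\Gamma\to\overline Z$ is an isomorphism over the corresponding point $\overline z\in\overline Z$. Each condition excludes only a nowhere dense closed analytic subset of $W$. The fibre $X_w=h^{-1}(w)$ is smooth of pure dimension $n-m$, and it is the preimage under $f'$ of the coset $S_w=q^{-1}(\overline z)$ of $S$. This coset is contained in $Z=f'(X')$. Hence
$$f_w=f'|_{X_w}:X_w\longrightarrow S_w$$
is surjective. Choose a point $z\in S_w(K)$ over which $f_w$ is smooth, and let $F=f_w^{-1}(z)$. Then $F$ is smooth, proper, non-empty and of pure dimension $r$. It need not be connected. Denote the closed immersions by
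$$F\stackrel{j}{\longrightarrow}X_w\stackrel{i}{\longrightarrow}X'.$$

\para Let $\mathfrak X'$ be a formal model of $X'$ with projective special fibre, and let $L$ be a very ample line bundle on $\mathfrak X'_k$. The schematic closure of $F$ in $\mathfrak X'$ is a formal model of $F$ on whose special fibre $L$ is very ample. Let $P\subset F$ be as in \ref{degree}, and let $D\ge1$ be the number of its $C$-points. None of these choices depends on $\ell$.

Let $\chi_1,\ldots,\chi_{2s}\in\Hom(T(A),\Z_\ell)$ be the $\ell$-adic components of the coordinates of $\rho$, and put
$$\beta=[\chi_1]\cdots[\chi_{2s}]\in H^{2s}(A,\Z_\ell),\qquad\omega=h^*[w]\cdot f'^*\beta\in H^{2m+2s}(X',\Z_\ell).$$

\begin{lem}\label{number} There is a unit $\epsilon\in\Z_\ell^\times$ such that $\int_{X'}\omega\cdot c(L)^r=\epsilon\,t^rD$ in $B_\ell$.
\end{lem}

\pf The $\chi_\nu$ restrict to a basis of $\Hom(T(S),\Z_\ell)$, and $\beta$ is invariant under translations. So \ref{volume} gives $\beta|_{S_w}=\epsilon[z]$ with $\epsilon\in\Z_\ell^\times$. By \ref{facts}(ii) we have $h^*[w]=i_*1$ and $f_w^*[z]=j_*1$. The projection formula yields
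$$\omega=i_*(i^*f'^*\beta)=\epsilon\,i_*(f_w^*[z])=\epsilon\,(i\circ j)_*1.$$
We extend Gysin maps and traces $B_\ell$-linearly. Using the projection formula again, the functoriality of $c(L)$ and \ref{degree}, we get
$$\omega\cdot c(L)^r=\epsilon\,(i\circ j)_*\big(c(L)^r|_F\big)=\epsilon\,t^r\,(i\circ j)_*[P].$$
By transitivity $(i\circ j)_*[P]$ is the sum of the classes of $D$ points of $X'_C$, so its trace is $D$.\epf

\noindent{\sc Proof of \ref{inj}:} The algebra $H^*(Y,\Lambda)$ satisfies Poincar\'e duality with top degree $2m+2s$, and $\psi$ takes a generator of the top degree to the image of $\omega$ in $H^*(X',\Lambda)$. By \ref{facts} we only have to see that this image is non-zero. For every $\ell$ the ring $B_\ell$ is a domain of characteristic zero and $\epsilon\,t^rD\ne0$. So by \ref{number} the class $\omega$ is not torsion, which settles the case $\Lambda=\Q_\ell$. If $\ell$ does not divide $pD$, then $B_\ell=\Z_\ell$ and $\epsilon\,t^rD$ is a unit. So $\omega$ is not divisible by $\ell$ in $H^*(X',\Z_\ell)$, which settles the case $\Lambda=\F_\ell$.\epf

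\section{Independence of $\ell$, and algebraicity of the Picard variety}
\label{secappl}

\para The variety $Y$ descends to a finitely generated field, which we embed into $\mathbb C$. Let $\Delta$ be the topological fundamental group of the resulting complex projective manifold. Then $\pi_1(Y)$ is the profinite completion $\widehat\Delta$, and $\pi_1(Y)_{\Q_\ell}$ arises by extension of scalars from the unipotent completion of $\Delta$ over $\Q$ (\cite{hm}, Appendix). By \cite{dgms}, together with the descent of formality to $\Q$ (\cite{su} Theorem 12.1), the Lie algebra of the latter is the completion of a finitely generated graded Lie algebra $\mathfrak g$ with quadratic relations. So \ref{main} gives:

\begin{cor}\label{quad} For every prime $\ell$ the Lie algebra of $\pi_1(X)_{\Q_\ell}$ is the completion of $\mathfrak g\otimes\Q_\ell$. In particular it is quadratically presented, and the dimensions of the quotients of its lower central series are independent of $\ell$.
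\end{cor}

The rational and the integral parts of \ref{main} can be combined as follows. Write $\Pi/\gamma_{c+1}$ for the maximal quotient of a profinite group $\Pi$ which is nilpotent of class at most $c$.

\begin{cor}\label{nilp} For every $c\ge1$ the homomorphism $\pi_1(X)/\gamma_{c+1}\to\widehat\Delta/\gamma_{c+1}$ induced by $u$ has finite kernel and an image of finite index.
\end{cor}

\pf Both groups are the products of their maximal pro-$\ell$ quotients, and on almost all factors the map is bijective. For any $\ell$ the two factors are nilpotent pro-$\ell$ groups, finitely generated by \ref{facts}(i). So they are compact $\ell$-adic Lie groups, and their Lie algebras are the quotients of class $c$ of the Lie algebras of the unipotent completions. By \ref{main} our map is bijective on these Lie algebras. Hence on this factor it has finite kernel and open image.\epf

\begin{cor}\label{alg} Suppose that for one prime $\ell$ the Lie algebra of $\pi_1(X)_{\Q_\ell}$ has no non-zero abelian direct factor, for example that its centre is trivial. Then $\Pic^0_X$ is an abelian variety.
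\end{cor}

\pf By \ref{main} this Lie algebra has the direct factor $\Q_\ell^{2s}$, so $s=0$. Hence $H^1(W,\Q_\ell)$ and $H^1(X,\Q_\ell)$ both map bijectively onto $H^1(X',\Q_\ell)$. Proposition \ref{alb} applies to $W$, $X$ and $X'$. It shows that
$$\Pic^0_W\longrightarrow\Pic^0_{X'}\longleftarrow\Pic^0_X$$
are homomorphisms of abeloid varieties which are bijective on rational $\ell$-adic Tate modules. So they are isogenies. Now $\Pic^0_W$ is an abelian variety, hence so is its quotient $\Pic^0_{X'}$ by a finite subgroup. Finally $\Pic^0_X$ is finite over $\Pic^0_{X'}$ and therefore projective.\epf

\para We end with a consequence in characteristic $p$. If a smooth projective variety has a {\it projective} lifting to characteristic zero, the next statement follows from Grothendieck's specialization theorem. Here the lifting need not be algebraizable.

\begin{cor} Let $X_0$ be a smooth, projective, geometrically connected $k$-variety which lifts to a flat formal scheme over $\cO_K$, and let $\Pi_0$ be its geometric fundamental group. There is a complex projective manifold with fundamental group $\Delta$ such that $(\Pi_0)_{\Q_\ell}\cong\widehat\Delta_{\Q_\ell}$ for all $\ell\ne p$, and $\Pi_0^{(\ell)}\cong\widehat\Delta^{(\ell)}$ for all but finitely many $\ell$.
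\end{cor}

\pf The generic fibre $X$ of the lifting is a manifold with projective reduction. Let $\ell\neq p$. Specialization identifies $H^*(X_{0,\overline k},\F_\ell)$ with $H^*(X,\F_\ell)$, see \cite{be}. Since $H^2(\Pi_0,\F_\ell)$ injects into $H^2(X_{0,\overline k},\F_\ell)$, Lemma \ref{stallings} applies to the specialization map $\pi_1(X)\to\Pi_0$ and gives $\pi_1(X)^{(\ell)}\cong\Pi_0^{(\ell)}$. Unipotent representations over $\Q_\ell$ factor through the maximal pro-$\ell$ quotient, so both claims follow from \ref{main}.\epf

\end{document}
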